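\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newcommand{\m}{\par\medskip\noindent}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fs}{\mathfrak s}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\title{Characterization of lattice-invariant function algebras\\
via real group orbits in flag manifolds}
\author{Claude}
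\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent
The complex analysis attached to a real semisimple group $G$ comes from its
orbits in the flag manifolds of $G^\C$ and from their cycle spaces. In
applications one is usually given only a lattice $\Gamma\subset G$, and one may
ask whether $\Gamma$ carries a function theory which $G$ does not.
\m
The main result is that on the Furstenberg boundary $G/P$ it does not, provided
that $\Gamma$ is irreducible and the real rank is at least two. Every
$\Gamma$-invariant closed subalgebra of $C(G/P)$, and every $\Gamma$-invariant
weak-$*$ closed subalgebra of $L^\infty(G/P)$, is the algebra of partially
holomorphic functions on one of finitely many explicit $G$-orbits in complex flag
manifolds. The algebras are not assumed to be closed under complex conjugation.
With that assumption one obtains the factor theorems of Dani and Margulis.
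\m
As an application, let $Y$ be a $\Gamma$-covering of any compact complex
manifold. Then the bounded holomorphic functions on $Y$ with continuous boundary
values on $G/P$ all come from one equivariant holomorphic map to a Hermitian
factor of $G/K$. If there is no such factor, they are constant.
\end{abstract}

\section{Introduction}

Let $G$ be a connected real semisimple Lie group with trivial center and no
compact factors, let $G^\C$ be its adjoint complexification, and let $K$ be a
maximal compact subgroup of $G$. The $G$-orbits in the flag manifolds of $G^\C$
were described by Wolf (\cite{W1}). An open orbit $D$ usually has no non-constant
holomorphic functions, and for this reason one passes to its cycle space. Fels and
Huckleberry (\cite{FH}) showed that very few domains arise in this way. For $G$
simple, the cycle space is a point, the bounded symmetric domain $G/K$, or the
Akhiezer--Gindikin domain $\Omega_{\rm AG}$ (\cite{AG}).
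\m
One of the original purposes of cycle spaces was to provide a function theory for
a lattice $\Gamma\subset G$ when $G/K$ is not Hermitian (see \cite{WW}). The
quotients of non-classical flag domains themselves are not algebraic
(\cite{GRT}). All of these results concern spaces on which the whole group $G$
acts. They leave open the possibility that $\Gamma$ has a complex analysis of its
own, unrelated to any $G$-invariant complex structure. Here we decide this
question for function theories which live on the Furstenberg boundary $F=G/P$,
where $P$ is a minimal parabolic subgroup.
\m
By such a function theory we mean a $\Gamma$-invariant subalgebra which is
uniformly closed in $C(F)$ or weak-$*$ closed in $L^\infty(F)$. Throughout,
algebras are complex and contain the constants, but {\it they need not be closed
under complex conjugation}. The model is the algebra of boundary values of the
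bounded holomorphic functions on a symmetric domain.
\m
Wolf's orbits provide a finite list of examples. Suppose that a parabolic subgroup
$Q\supset P$ acts holomorphically on a Hermitian factor $\Omega$ of the symmetric
space of its Levi component. We allow $Q=G$, and we allow $\Omega$ to be reducible
or a point. Then $O=G\times_Q\Omega$ is a $G$-orbit in a complex flag manifold,
and its holomorphic arc components are the copies of $\Omega$. Let $H^\infty(O)$
be the algebra of bounded measurable functions on $O$ which are holomorphic on
these components, and let $A(O)$ consist of those which are continuous on the
closure of $O$. Taking boundary values, we regard them as subalgebras of
$L^\infty(F)$ and $C(F)$ (see \S\ref{orbits}).
\m
{\bf Theorem} (see \ref{main}): {\it Let $G$ have real rank at least two and let
$\Gamma$ be an irreducible lattice. The $\Gamma$-invariant weak-$*$ closed
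subalgebras of $L^\infty(F)$ are exactly the algebras $H^\infty(O)$. The
$\Gamma$-invariant closed subalgebras of $C(F)$ are exactly the algebras $A(O)$.}
\m
If $G$ is simple of real rank $r$, each list has $2^{r+1}$ members in the
Hermitian case and $2^r$ members otherwise. In the latter case all of the algebras
are closed under conjugation. For example, if $n\ge3$ and $f$ is any non-constant
continuous complex function on $\R\mathbb P^{n-1}$, then the polynomials in the
$SL_n(\Z)$-translates of $f$ are dense in $C(\R\mathbb P^{n-1})$. The translates of
$\bar f$ are not needed. For $n=2$ the disk algebra shows that this is false.
\m
Let us describe the earlier work. For algebras which are closed under conjugation,
the first statement is the factor theorem of Margulis (\cite{Ma}, Theorem IV.2.11)
and the second is that of Dani (\cite{D}). Their non-commutative extensions (e.g.,
\cite{BH}, \cite{HL}) also concern self-adjoint algebras. Non-self-adjoint algebras
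which are invariant under a {\it transitive} group have been studied on spheres,
on boundaries of symmetric domains and on other homogeneous spaces (\cite{AV},
\cite{A1}, \cite{A2}, \cite{NR}, \cite{Gi}). Our \S\ref{slices} treats
$G$-invariant algebras and overlaps with that work. The closest results for
lattices are those of Mok (\cite{Mo}) and of Mok and Wong (see \cite{MW}). They
start with an equivariant holomorphic map defined on a bounded symmetric domain of
higher rank, and study the pulled-back algebra by means of boundary values and
ergodicity. Mok's embedding theorem for irreducible domains is recovered in
Corollary \ref{mok}.
\m
In the theorem above no complex structure is given in advance. It can therefore be
used to {\it construct} holomorphic maps to symmetric domains.
\m
{\bf Theorem} (see \ref{period}): {\it Let $\Gamma$ be as above and let $Y$ be a
connected Galois covering, with group $\Gamma$, of a compact complex manifold or of
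a Zariski open subset of one. There are a Hermitian factor $\Omega$ of $G/K$,
possibly a point, and an equivariant holomorphic map $\Phi:Y\to\Omega$ with the
following property. The bounded holomorphic functions on $Y$ which have continuous
boundary values on $F$ are exactly the functions $\varphi\circ\Phi$, where
$\varphi$ is holomorphic on $\Omega$ and continuous on $\overline\Omega$.}
\m
Thus one non-constant function of this kind produces a period map of classical
type. No K\"ahler hypothesis is made. The continuity at the boundary is a real
restriction of our method: we do not determine all bounded holomorphic functions
on $Y$ (see \cite{LZ} for this circle of problems).
\m
As in (\cite{FH}), the proof is a reduction to slices of rank one. The contraction
argument of \S\ref{contraction} is that of Margulis, arranged so that it applies
to linear subspaces in both topologies. It gives information on the restrictions
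of a function to the spheres in $F$ which are defined by the simple roots. In
\S\ref{slices} we show that this information determines a $G$-invariant algebra.
The theorems are deduced in \S\ref{lattices}.

\section{Function algebras of $G$-orbits}

\subsection{The fibers of $F$}\label{fibers}

Fix an Iwasawa decomposition $G=K\exp(\fa)N$. Let $M$ be the centralizer of $\fa$
in $K$, let $P=M\exp(\fa)N$, and let $\Pi$ be the set of simple restricted roots.
The base points of $F$ and $G/K$ are denoted by $o$ and $x_0$. Null sets always
refer to the smooth measure class.
\m
For $S\subset\Pi$ let $P_S\supset P$ be the associated parabolic subgroup, $N_S$
its unipotent radical and $\bar N_S$ the opposite group. Put
$\fa_S=\bigcap_{\alpha\in S}\ker\alpha$. The root spaces $\g_{\pm\alpha}$,
$\alpha\in S$, generate a connected semisimple subgroup $G_S$, and
$P_S=G_SM\exp(\fa_S)N_S$. Set
$$K_S=K\cap G_S,\qquad X_S=G_S\cdot x_0,\qquad F_S=P_S\cdot o=K_S\cdot o.$$
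The irreducible factors of the symmetric space $X_S$ correspond to the connected
components of $S$, and $F_S$ is its Furstenberg boundary. We let $P_S$ act on
$X_S$ with $\exp(\fa_S)N_S$ acting trivially, as it does on $F_S$. The Poisson
transform
$$\cP h(gx_0)=\int_{K_S}h(gk\cdot o)\,dk,\qquad h\in L^\infty(F_S),\ g\in G_S,$$
is $P_S$-equivariant and injective (\cite{Fu}). The value of $\cP h$ at a point,
and each derivative there, is weak-$*$ continuous in $h$. If $S=\{\alpha\}$, we use
the subscript $\alpha$. Then $X_\alpha$ has rank one and $F_\alpha$ is a sphere.
\m
The set $U_S=\bar N_S\cdot F_S\cong\bar N_S\times F_S$ is open and conull in $F$.
Let $\pi_S:U_S\to F_S$ be the projection. For $f\in L^\infty(F)$ the restriction
$$f_{g,S}(y):=f(gy),\qquad y\in F_S,$$
is a well-defined element of $L^\infty(F_S)$ for almost every $g\in G$. If
$\cC\subset L^\infty(F_S)$ is a $P_S$-invariant weak-$*$ closed algebra, define
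$$\Ind_S\cC:=\{f\in L^\infty(F): f_{g,S}\in\cC\ \text{for almost every }g\}.$$
This is a $G$-invariant algebra. It is weak-$*$ closed, because it is defined by
the equations $\iint\chi(g)\psi(y)f(gy)\,dy\,dg=0$, where $\chi\in C_c(G)$ and
$\psi$ runs through a countable dense subset of the annihilator of $\cC$ in
$L^1(F_S)$. For continuous $f$ the condition holds for almost every $g$ only if it
holds for every $g$. Finally, $\bar N_SP_S$ is conull in $G$ and
$(h\circ\pi_S)_{\bar np,S}=h\circ p$. Hence
\begin{equation}\label{star}
h\circ\pi_S\in\Ind_S\cC\iff h\in\cC .
\end{equation}

\subsection{Hermitian roots}

We use the following standard facts (see \cite{He}, Chapter VIII and Table VI of
Chapter X, and \cite{W2}).
\begin{enumerate}
\item[(H1)] A non-compact simple group is Hermitian if and only if its restricted
root system has type $C_r$ or $BC_r$, $r\ge1$, and the longest roots have
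multiplicity one. The longest roots are written $\pm2e_i$. The simple roots are
the $e_i-e_{i+1}$ and the {\it last root}, which is $2e_r$ or $e_r$.
\item[(H2)] In its Harish-Chandra realization a Hermitian symmetric space is a
bounded, convex, circled domain with $x_0=0$. The action extends continuously to
the closure, and the Shilov boundary is a real flag manifold of the group. The
isotropy group of $0$ acts linearly. On the span of each irreducible factor it
acts irreducibly, and its center contains the scalar rotations of that factor.
\item[(H3)] The subalgebras $\fs_i\cong\mathfrak{sl}_2(\R)$ generated by
$\g_{\pm2e_i}$ commute. The orbit of $0$ under the group of $\fs_i$ is a linear
complex disk.
\end{enumerate}
For $\alpha\in\Pi$ let $\hat\alpha$ be the largest multiple of $\alpha$ which is a
root. If $\dim\g_{\hat\alpha}=1$, then $\g_{\pm\hat\alpha}$ define a hyperbolic
plane $\Delta_\alpha\subset X_\alpha$ through $x_0$. An element of $M$ acts on
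$\g_{\hat\alpha}$ by $+1$ or $-1$, and accordingly on $\Delta_\alpha$ as the
identity or as a reflection.

\begin{defn}
A root $\alpha\in\Pi$ is {\it Hermitian} if $\dim\g_{\hat\alpha}=1$ and $M$ acts
trivially on $\g_{\hat\alpha}$.
\end{defn}

\begin{lem}\label{roots}
The Hermitian roots are the last roots of the Hermitian simple factors of $G$. If
$T\subset\Pi$ is connected and non-empty, then $X_T$ has a $P_T$-invariant complex
structure if and only if $T$ contains a Hermitian root $\alpha$. In this case
$\alpha$ is the last root of $G_T$, and there are two such structures. They induce
the two orientations of $\Delta_\alpha$.
\end{lem}

\begin{proof}
Let $\alpha$ be Hermitian. For any restricted root $\beta$ there is a homomorphism
$SL_2(\R)\to G$ with coroot $\beta^\vee$. The image $\exp(i\pi\beta^\vee)$ of $-I$
lies in $M$ and acts on $\g_{\hat\alpha}$ by
$(-1)^{\langle\hat\alpha,\beta^\vee\rangle}$. Thus every
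$\langle\hat\alpha,\beta^\vee\rangle$ is even. In an irreducible root system this
happens only for the roots $\pm2e_i$ of $C_r$ and $BC_r$. By (H1), the simple
factor containing $\alpha$ is Hermitian and $\alpha$ is its last root.

A connected set $T$ containing $\alpha$ is a terminal segment of the diagram. So
$G_T$ is also Hermitian with last root $\alpha$, and $X_T$ has exactly two
$G_T$-invariant complex structures. By (H3), $\Delta_\alpha$ is a complex disk for
both. Since $M$ is the identity on this disk, it preserves both structures.

Conversely, suppose that $X_T$ has a $P_T$-invariant complex structure. This holds,
for instance, if $G_T$ is a Hermitian simple factor of $G$. Let $\alpha$ be the last
root of $G_T$. Then $M$ cannot reflect the complex disk $\Delta_\alpha$, so
$\alpha$ is Hermitian.
\end{proof}

\subsection{The algebras $H^\infty(O)$ and $A(O)$}\label{orbits}

\begin{defn}
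An {\it admissible pair} $(S,\Omega)$ consists of a subset $S\subset\Pi$ and a
factor $\Omega=X_T$ of $X_S$ with a $P_S$-invariant complex structure. Here $T$ is a
union, possibly empty, of components of $S$, each containing a Hermitian root.
\end{defn}

Fix such a pair. Let $A(\Omega)$ be the algebra of continuous functions on
$\overline\Omega$ which are holomorphic on $\Omega$. By (H2), the polynomials are
dense in $A(\Omega)$ and its spectrum is $\overline\Omega$. The group $P$ has a
unique fixed point in the Shilov boundary. This gives a $P_S$-equivariant map
$\sigma$ from $F_S$ onto that boundary, and by $\varphi\mapsto\varphi\circ\sigma$
we regard $A(\Omega)$ as a closed subalgebra of $C(F_S)$. Functions on $\Omega$ are
also regarded as functions on $X_S$.

\begin{lem}\label{hardy}
{\bf (Boundary values)} The Poisson transform is an algebra isomorphism from the
weak-$*$ closure of $A(\Omega)$ in $L^\infty(F_S)$ onto the algebra
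$H^\infty(\Omega)$ of bounded holomorphic functions. The continuous elements of
this closure are those of $A(\Omega)$.
\end{lem}

\begin{proof}
Let $c_t$ be the central one-parameter subgroup of $K_T$ which acts on $\Omega$ by
$e^{it}$. For $\varphi\in A(\Omega)$, averaging over $c_t$ gives
$\cP(\varphi\circ\sigma)(x_0)=\varphi(0)$. By equivariance
$\cP(\varphi\circ\sigma)=\varphi$. Multiplication is separately weak-$*$
continuous, so $\cP$ is a homomorphism from the closure into $H^\infty(\Omega)$. If
$\varphi\in H^\infty(\Omega)$ and $\varphi_r(z)=\varphi(rz)$, then any weak-$*$
limit of $\varphi_r\circ\sigma$ as $r\to1$ has Poisson transform $\varphi$.

Finally, let $h$ be continuous with $\cP h=\varphi\in H^\infty(\Omega)$. The
Abel means $h_r$ of $h$ for the circle action $c_t$ converge uniformly to $h$, and
$\cP h_r=\varphi_r$. By injectivity $h_r=\varphi_r\circ\sigma\in A(\Omega)$.
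\end{proof}

From now on $H^\infty(\Omega)$ is identified with this closure.

\begin{lem}\label{linear}
{\bf (Linear terms)} Let $\cC\subset A(\Omega)$ be a closed $G_T$-invariant
subalgebra. Suppose that for each irreducible factor of $\Omega$ some function in
$\cC$ depends on the corresponding variable $z_j$. Then $\cC=A(\Omega)$.
\end{lem}

\begin{proof}
By transitivity, some function in $\cC$ has non-zero $z_j$-derivative at $0$. Its
linear term in $z_j$ is a Fourier coefficient for the scalar rotations of the
factors, so it lies in $\cC$. By irreducibility $\cC$ contains all linear functions
of $z_j$. Hence it contains all polynomials.
\end{proof}

For the admissible pair $(S,\Omega)$ we now put $O=G\times_{P_S}\Omega$ and
$$H^\infty(O):=\Ind_SH^\infty(\Omega),\qquad A(O):=H^\infty(O)\cap C(F).$$
The real functions in $H^\infty(O)$ are those in $L^\infty(G/P_S)$, and
$H^\infty(\Omega)$ is recovered by (\ref{star}). Thus different pairs give different
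algebras. The following explains their geometric meaning.

\begin{prop}\label{spectrum}
The space $O$ is a $G$-orbit in a flag manifold of $G^\C$. Its holomorphic arc
components are the fibers of $O\to G/P_S$, and its closure is the spectrum of $A(O)$.
\end{prop}

\begin{proof}
The compact dual of $\Omega$ is $P_S^\C/R$ for a parabolic subgroup $R$ of $G^\C$.
It is the fiber of $G^\C/R\to G^\C/P_S^\C$. The base contains $G/P_S$ as a compact,
totally real orbit. Hence the $G$-orbit of a point of $\Omega$ is $O$, its closure
is $G\times_{P_S}\overline\Omega$, and every holomorphic disk in $O$ lies in a fiber.

A character of $A(O)$ restricts on $C(G/P_S)$ to evaluation at a point, which we may
take to be the base point. Multiplying by cut-off functions on $G/P_S$, we see that
it annihilates all functions which vanish on $F_S$. Applying such cut-offs to the
functions $h\circ\pi_S$ shows that restriction to $F_S$ maps $A(O)$ onto
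$A(\Omega)$. So the character is given by a point of $\overline\Omega$.
\end{proof}

\section{Contraction to the fibers}\label{contraction}

\subsection{Smoothing}

For a bounded Borel function $u$ on $F$ and $\chi\in C_c(G)$ put
$$(\chi*u)(b)=\int_G\chi(g)\,u(g^{-1}b)\,dg.$$
This function is continuous, since
$(\chi*u)(g\cdot o)=\int\chi(gx^{-1})u(x\cdot o)\,dx$.

\begin{lem}\label{smooth}
The map $\cV\mapsto\cV\cap C(F)$ is a bijection from the $G$-invariant weak-$*$
closed subalgebras of $L^\infty(F)$ to the $G$-invariant closed subalgebras of
$C(F)$. Its inverse is weak-$*$ closure. The same holds for $G_S$ acting on $F_S$.
\end{lem}

\begin{proof}
If $u\in\cV$, then $\chi*u\in\cV\cap C(F)$, and $\chi*u\to u$ weak-$*$ as $\chi$
runs through an approximate identity. Conversely, let $\cC\subset C(F)$ be a closed
invariant algebra and let $u$ be a continuous function in its weak-$*$ closure. If a
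measure $\lambda$ annihilates $\cC$, then $v\mapsto\int\chi*v\,d\lambda$ is weak-$*$
continuous and vanishes on $\cC$. Hence $\chi*u\in\cC$. Now $\chi*u\to u$ uniformly,
so $u\in\cC$.
\end{proof}

For a $G$-invariant weak-$*$ closed algebra $\cV$ and $S\subset\Pi$ define
$$\cV_S:=\{h\in L^\infty(F_S):h\circ\pi_S\in\cV\}.$$
This is a weak-$*$ closed algebra. It is $P_S$-invariant, because $\pi_S$ commutes
with $G_SM$.

\subsection{The contraction lemma}

Given $S$, choose $s\in\exp(\fa_S)$ with $\alpha(\log s)>0$ for all
$\alpha\in\Pi\smallsetminus S$. Then $s$ fixes $F_S$ pointwise and contracts
$\bar N_S$. Hence $s^n\to\pi_S$ locally uniformly on $U_S$.

\begin{lem}\label{zoom}
For $f\in L^\infty(F)$ there is a sequence $n_j\to\infty$ such that, for almost
every $g\in G$,
$$f\circ gs^{n_j}\longrightarrow f_{g,S}\circ\pi_S\quad\text{in }L^1(F).$$
In particular $\cV\subset\Ind_S\cV_S$ for every $G$-invariant weak-$*$ closed
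algebra $\cV$.
\end{lem}

\begin{proof}
Choose a bounded Borel representative of $f$ and put $\phi(g)=f(g\cdot o)$. Let
$b=\bar np\cdot o$ with $\bar n\in\bar N_S$ and $p\in P_S$. Then
$f(gs^nb)=\phi(gu_np)$, where $u_n=s^n\bar ns^{-n}\to e$, and
$f(g\pi_S(b))=\phi(gp)$. Right translation is continuous on $L^1_{\rm loc}(G)$, so
$$\int_E|f(gs^nb)-f(g\pi_S(b))|\,dg\to0$$
for every compact $E\subset G$. Integrate over $b$, apply Fubini's theorem, and pass
to a subsequence which converges for almost every $g$. The last statement follows
because bounded $L^1$-convergence implies weak-$*$ convergence.
\end{proof}

\begin{lem}\label{dense}
Let $\Gamma$ be an irreducible lattice, let $S\ne\Pi$, and let $n_j\to\infty$. Then
almost every $g\in G$ has the following property. For each $g'\in G$ there are
$\gamma_i\in\Gamma$, $g_i\to g'$ and $j_i\to\infty$ with
$\gamma_i=gs^{n_{j_i}}g_i^{-1}$.
\end{lem}

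\begin{proof}
By the Howe--Moore theorem (see \cite{Z}, Theorem 2.2.20), right translation by $s$
is mixing for the invariant probability measure $\mu$ on $\Gamma\backslash G$. Let
$W$ be open and non-empty, and let $E$ be the set of $x$ with $xs^{n_j}\notin W$
for all $j\ge j_0$. Then $0=\mu(E\cap Ws^{-n_j})\to\mu(E)\mu(W)$, so $\mu(E)=0$.
Letting $W$ run through a countable base, we see that for almost every $g$ all tails
of the sequence $\Gamma gs^{n_j}$ are dense. This is the assertion.
\end{proof}

\begin{prop}\label{contract}
{\bf (Contraction)} Let $\Gamma$ be an irreducible lattice. Let $\cA$ be a
$\Gamma$-invariant algebra which is either weak-$*$ closed in $L^\infty(F)$ or closed
in $C(F)$. Let $\cV$ be the weak-$*$ closure of the $G$-invariant algebra
$\cA_0=\bigcap_{g\in G}g\cA$. Then
$$\cA\subset\Ind_S\cV_S\qquad\text{for all }S\ne\Pi.$$
\end{prop}

\begin{proof}
Let $f\in\cA$. Choose $n_j$ by Lemma \ref{zoom}, and let $g$ satisfy the conclusions
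of both lemmas. Put $u=f_{g,S}\circ\pi_S$, extended by zero outside $U_S$. We must
show that $u\in\cV$. For $g'\in G$, with the notation of Lemma \ref{dense},
$$f\circ\gamma_i=(f\circ gs^{n_{j_i}})\circ g_i^{-1}.$$
These functions belong to $\cA$, are uniformly bounded, and converge in $L^1(F)$ to
$u\circ g'^{-1}$. If $\cA$ is weak-$*$ closed, it therefore contains all
$G$-translates of $u$, and $u\in\cA_0$.

Now let $\cA$ be closed in $C(F)$. Since $f$ is continuous,
$f\circ\gamma_i\to u\circ g'^{-1}$ at every point of $g'U_S$. Let $\lambda$ be a
measure which annihilates $\cA$. For each $b\in F$ the set of $g'$ with
$b\notin g'U_S$ is null. By Fubini's theorem, $|\lambda|(F\smallsetminus g'U_S)=0$
for almost every $g'$. For these $g'$ dominated convergence gives
$\int u\circ g'^{-1}\,d\lambda=0$. Hence $\int\chi*u\,d\lambda=0$ for all
$\chi\in C_c(G)$. By the Hahn--Banach theorem the continuous functions $\chi*u$
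lie in $\cA$. They form a $G$-invariant set, so they lie in $\cA_0$. Letting $\chi$
run through an approximate identity, we obtain $u\in\cV$.
\end{proof}

\section{Rank-one slices}\label{slices}

In this section $\cV$ is a $G$-invariant weak-$*$ closed subalgebra of
$L^\infty(F)$. No lattice is involved and the rank is arbitrary. We determine the
algebras $\cV_\alpha$ on the spheres $F_\alpha$, and then reconstruct $\cV$ from
them.

\subsection{Invariant algebras on spheres}

For the complex ball the following is classical (\cite{AV}, \cite{NR}). We give a
proof which covers all spaces of rank one.

\begin{prop}\label{sphere}
The algebra $\cV_\alpha$ is $\C$, or $L^\infty(F_\alpha)$, or $H^\infty(X_\alpha)$
for an invariant complex structure on $X_\alpha$. In the last case $\alpha$ is
Hermitian.
\end{prop}

\begin{proof}
By Lemma \ref{smooth} it is enough to determine $\cC=\cV_\alpha\cap C(F_\alpha)$.
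The group $G_\alpha$ is doubly transitive on $F_\alpha$. So if $\cC$ contains a
non-constant real function, then its real functions separate points, and
$\cC=C(F_\alpha)$. Assume that all real functions in $\cC$ are constant.

Let $\fp$ be the tangent space of $X_\alpha$ at $x_0$. It is an irreducible real
$K_\alpha$-module. Differentiating the Poisson kernel gives
$$d(\cP h)_{x_0}(v)=\int_{F_\alpha}h\,\ell_v,\qquad v\in\fp^\C,$$
where the integral is taken with the $K_\alpha$-invariant probability measure. The
map $v\mapsto\ell_v$ is linear, $K_\alpha$-equivariant and injective. It commutes
with conjugation, and each $\ell_v$ has mean zero.

The $K_\alpha$-module $L^2(F_\alpha)$ is multiplicity free (\cite{Ko}). Therefore
the orthogonal projection onto $\ell(\fp^\C)$ is a sum of isotypic projections. It is
given by a convolution over $K_\alpha$ and so preserves $\cC$. Let
$\ell(\fq)\subset\cC$ be the image of $\cC$. Then $\fq$ is $K_\alpha$-invariant, and
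$\fq\cap\bar\fq=0$ by our assumption on real functions.

If $\fq=0$, then $d(\cP h)$ vanishes at $x_0$ for all $h\in\cC$. By invariance it
vanishes everywhere, so $\cC=\C$.

If $\fq\neq0$, then $\fp^\C=\fq\oplus\bar\fq$, and $\fq$ is the $(0,1)$-space of an
invariant complex structure on $X_\alpha$. The bilinear form $\int\ell_v\ell_w$ is
invariant under scalar rotations, so it vanishes on $\fq\times\fq$. Thus
$\bar\partial\cP h=0$ at $x_0$ for all $h\in\cC$, and by invariance everywhere. Lemmas
\ref{hardy} and \ref{linear}, whose proofs use only the action of $G_\alpha$, give
$\cC=A(X_\alpha)$. Since $\cC$ is $M$-invariant, $M$ acts holomorphically on
$X_\alpha$. By Lemma \ref{roots}, $\alpha$ is Hermitian.
\end{proof}

These algebras define an admissible pair. Put
$$S:=\{\alpha\in\Pi:\cV_\alpha\ne L^\infty(F_\alpha)\},\qquad
S^+:=\{\alpha\in S:\cV_\alpha\ne\C\}.$$
Let $T$ be the union of the components of $S$ which meet $S^+$. By Lemma \ref{roots},
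each such component contains exactly one root $\alpha\in S^+$. Give the
corresponding factor of $X_T$ the invariant complex structure which agrees on
$\Delta_\alpha$ with the one defined by $\cV_\alpha$. Call the resulting domain
$\Omega$. {\it The pair $(S,\Omega)$ depends only on the algebras $\cV_\alpha$.}
This notation is kept for the rest of the section.

\subsection{Real functions}

\begin{prop}\label{real}
We have $L^\infty(G/P_S)\subset\cV$ and $\cV=\Ind_S\cV_S$.
\end{prop}

\begin{proof}
The continuous functions in $\cV\cap\overline\cV$, where the bar denotes complex
conjugation, form a $G$-invariant $C^*$-algebra. Its spectrum is an equivariant
quotient of $F$, hence of the form $G/P_{S'}$. By Lemma \ref{smooth},
$\cV\cap\overline\cV=L^\infty(G/P_{S'})$.

If $\alpha\in S'$, all real functions in $\cV$ lie in $\Ind_\alpha\C$. By
(\ref{star}) the real functions in $\cV_\alpha$ are constant, so $\alpha\in S$. If
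$\alpha\notin S'$, some real function in $C(G/P_{S'})$ is non-constant on
$F_\alpha$. Its restriction lies in $\cV_\alpha$ by Lemma \ref{zoom}, so
$\alpha\notin S$ by Proposition \ref{sphere}. Thus $S'=S$.

By Lemmas \ref{zoom} and \ref{smooth} it remains to show that every continuous
$f\in\Ind_S\cV_S$ belongs to $\cV$. On $U_S\cong\bar N_S\times F_S$ such a function
is a bounded pointwise limit of finite sums
$$\sum_j{\bf 1}_{E_j}(\bar n)\,f_{\bar n_j,S}(y),$$
where the $E_j\subset\bar N_S$ are small disjoint Borel sets and $\bar n_j\in E_j$.
In each term the first factor lies in $L^\infty(G/P_S)\subset\cV$. The second lies in
$\cV$ by the definition of $\cV_S$. Hence $f\in\cV$.
\end{proof}

\subsection{The polydisk property}

The essential point is that holomorphic extendability along the spheres implies
holomorphic extendability to $\Omega$.

\begin{prop}\label{polydisk}
$\cV_S=H^\infty(\Omega)$.
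\end{prop}

\begin{proof}
Let $\cC=\cV_S\cap C(F_S)$ and $h\in\cC$. For $\beta\in S$, Lemma \ref{zoom} gives
$h\circ\pi_S\in\Ind_\beta\cV_\beta$. Since $h$ is continuous, this means that
\begin{equation}\label{restr}
(h\circ p)|_{F_\beta}\in\cV_\beta\qquad\text{for all }p\in P_S,\ \beta\in S.
\end{equation}
In particular $p\mapsto h(p\cdot o)$ is right invariant under $G_\beta$ for
$\beta\in S\smallsetminus S^+$. It is thus invariant under the normal subgroup
$G_{S\smallsetminus T}$ of $G_S$, and $\cP h$ is a function on $\Omega$. We show that
it is holomorphic on each irreducible factor.

Let $T'$ be a component of $T$, and let $\alpha\in S^+$ be its last root. We use the
notation of (H1) and (H3) for $G_{T'}$. Let $Z_0$ be the central element of the Lie
algebra of $K_{T'}$ for which $\exp(tZ_0)$ acts on $X_{T'}$ by $e^{it}$. Let
$Z_i\in\fs_i$ generate the same rotation of the $i$-th disk. Then $Z_0-\sum Z_i$
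acts trivially on the tangent space of each disk, so it commutes with every $\fs_i$.
Hence it commutes with the $Z_i$ and lies in the Lie algebra of $M$. Consequently
\begin{equation}\label{diag}
\exp(tZ_0)\,k\cdot o=k\exp\bigl(t(Z_1+\dots+Z_r)\bigr)\cdot o,\qquad k\in K_S.
\end{equation}

The curve $\exp(tZ_r)\cdot o$ is the positively oriented boundary of the linear disk
$\Delta_\alpha$ in the ball $X_\alpha$. By (\ref{restr}), for every $k\in K_S$ the
function $t\mapsto h(k\exp(tZ_r)\cdot o)$ has no negative Fourier coefficients.

The reflections in the roots $\beta\in T'\smallsetminus\{\alpha\}$ generate all
permutations of $e_1,\dots,e_r$. So the group generated by these $K_\beta$ contains
an element $w_i$ with $\Ad(w_i)\fs_r=\fs_i$. It acts holomorphically, and therefore
$\Ad(w_i)Z_r=Z_i$. The right invariance of $h$ under $w_i$ gives
$$h(k\exp(tZ_i)\cdot o)=h(kw_i\exp(tZ_r)\cdot o).$$
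Thus these functions also have no negative Fourier coefficients. The $Z_i$ commute,
so the function
$$(t_1,\dots,t_r)\mapsto h\bigl(k\exp(t_1Z_1+\dots+t_rZ_r)\cdot o\bigr)$$
has this property in each variable. It belongs to the polydisk algebra, and its
restriction to the diagonal belongs to the disk algebra. By (\ref{diag}),
$$\int_0^{2\pi}h(\exp(tZ_0)\,y)\,e^{it}\,dt=0\qquad\text{for all }y\in F_S.$$
Write the points of $\Omega$ as $(z,z')$ with $z\in X_{T'}$. Applying the Poisson
transform, we get $\int_0^{2\pi}\cP h(e^{it}z,z')\,e^{it}\,dt=0$. The first order term
at $z=0$ shows that $\bar\partial_z\cP h(0,z')=0$. This applies to all
$G_S$-translates of $h$, so $\bar\partial_z\cP h=0$ everywhere.

Hence $\cP h$ is holomorphic, and $\cC\subset A(\Omega)$ by Lemma \ref{hardy}.
Suppose that no function in $\cC$ depends on $z$. Then all of them are constant on
the spheres $pF_\alpha$, $p\in P_S$. Proposition \ref{real} and Lemma \ref{smooth} give
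$\cV\subset\Ind_\alpha\C$, so $\cV_\alpha=\C$ by (\ref{star}). This contradicts
$\alpha\in S^+$. Lemma \ref{linear} now yields $\cC=A(\Omega)$, and the result follows
from Lemma \ref{smooth}.
\end{proof}

\begin{thm}\label{local}
Every $G$-invariant weak-$*$ closed subalgebra $\cV$ of $L^\infty(F)$ equals
$H^\infty(O)$ for a unique admissible pair. Moreover
$$\cV=\bigcap_{\alpha\in\Pi}\Ind_\alpha\cV_\alpha.$$
\end{thm}

\begin{proof}
The first statement follows from Propositions \ref{real} and \ref{polydisk}. They
also show that $\cV$ is determined by the algebras $\cV_\alpha$. The intersection
$\cW$ on the right is a $G$-invariant weak-$*$ closed algebra. It contains $\cV$ by
Lemma \ref{zoom}, and $\cW_\alpha\subset\cV_\alpha$ by (\ref{star}). Thus
$\cW_\alpha=\cV_\alpha$ for all $\alpha$, and therefore $\cW=\cV$.
\end{proof}

\section{Lattices and the characterization of invariant algebras}\label{lattices}

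From now on $G$ has real rank at least two and $\Gamma$ is an irreducible lattice
in $G$.

\subsection{The factor theorem without conjugation}

\begin{thm}\label{main}
Every $\Gamma$-invariant weak-$*$ closed subalgebra of $L^\infty(F)$ equals
$H^\infty(O)$, and every $\Gamma$-invariant closed subalgebra of $C(F)$ equals
$A(O)$, for a unique admissible pair $(S,\Omega)$. In particular, all of these
algebras are $G$-invariant.
\end{thm}

\begin{proof}
Let $\cA$ be such an algebra, and define $\cA_0$ and $\cV$ as in Proposition
\ref{contract}. Since the rank is at least two, that proposition applies to every
set $\{\alpha\}$. Together with Theorem \ref{local} it gives
$$\cA\subset\bigcap_{\alpha\in\Pi}\Ind_\alpha\cV_\alpha=\cV=H^\infty(O).$$
In the measurable case $\cV=\cA_0\subset\cA$. In the continuous case
$\cV\cap C(F)=\cA_0\subset\cA$ by Lemma \ref{smooth}. Thus $\cA=H^\infty(O)$ or
$\cA=A(O)$, respectively. Uniqueness follows from \S\ref{orbits} and Lemma
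\ref{smooth}.
\end{proof}

\begin{cor}
If $G$ has no Hermitian simple factor, then the invariant algebras are exactly the
algebras $L^\infty(G/Q)$, respectively $C(G/Q)$, with $Q\supset P$ parabolic. If $G$
is simple and Hermitian of real rank $r$, then besides these $2^r$ algebras there
are exactly $2^r$ others.
\end{cor}

\begin{proof}
Apply Lemma \ref{roots}. In the first case $\Omega$ is always a point. In the second
case there are $2^{r-1}$ sets $S$ which contain the Hermitian root, and for each of
them there are two complex structures.
\end{proof}

\begin{cor}
Let $\Gamma$ act by automorphisms on a uniform algebra whose Shilov boundary is a
continuous equivariant image of $F$. Then its spectrum is equivariantly homeomorphic
to the closure of a $G$-orbit in a flag manifold of $G^\C$.
\end{cor}

\begin{proof}
The algebra embeds isometrically and equivariantly in $C(F)$. Apply Theorem
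\ref{main} and Proposition \ref{spectrum}.
\end{proof}

The last assertion of the next corollary is the embedding theorem of Mok
(\cite{Mo}). Mok and Wong have obtained further information on the inverse of such
an embedding (see \cite{MW}).

\begin{cor}\label{mok}
Let $\Omega=G/K$ be an irreducible bounded symmetric domain. The only
$\Gamma$-invariant weak-$*$ closed subalgebras of $H^\infty(\Omega)$ are $\C$ and
$H^\infty(\Omega)$. In particular, let $\Psi:\Omega\to Y$ be an equivariant holomorphic
map to a complex $\Gamma$-manifold. If some bounded holomorphic function on $Y$ is
non-constant on its image, then $\Psi$ is an injective immersion.
\end{cor}

\begin{proof}
Such a subalgebra has no non-constant real functions, so $S=\Pi$. This gives the
first statement. Hence $\Psi^*H^\infty(Y)$ is weak-$*$ dense in $H^\infty(\Omega)$, and
so it separates points and tangent vectors.
\end{proof}

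\subsection{Period maps}

Let $\Gamma$ act by biholomorphisms on a connected complex manifold $Y$. Consider
the condition
\begin{enumerate}
\item[(L)] Every bounded $\Gamma$-invariant plurisubharmonic function on $Y$ is
constant.
\end{enumerate}
By the maximum principle, (L) holds if the action is cocompact. It also holds if $Y$
is a $\Gamma$-covering of a Zariski open subset of a compact complex manifold, since
bounded plurisubharmonic functions extend across analytic sets.
\m
Let $\nu$ be the $K$-invariant probability measure on $F$. For a sequence in
$\Gamma$ and $\xi\in F$, write $\gamma_n\to\xi$ if $\gamma_n\nu$ converges weakly to the
Dirac measure at $\xi$. Every $\xi$ is such a limit. Indeed, the set of limits is
closed, and by Lemma \ref{dense} with $S=\emptyset$ it contains $g\cdot o$ for almost
every $g$.

\begin{defn}
A bounded holomorphic function $f$ on $Y$ has {\it continuous boundary values} if
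there is $\hat f\in C(F)$ such that $f(\gamma_ny)\to\hat f(\xi)$ whenever $y\in Y$ and
$\gamma_n\to\xi$. The algebra of these functions is denoted by $\cB(Y)$.
\end{defn}

The algebra $\cB(Y)$ is uniformly closed and $\Gamma$-invariant, and $f\mapsto\hat f$
is an equivariant homomorphism.

\begin{lem}\label{max}
{\bf (Maximum principle)} If {\rm (L)} holds, then $\sup_Y|f|=\max_F|\hat f|$ for all
$f\in\cB(Y)$.
\end{lem}

\begin{proof}
Let $c=\sup|f|$. Clearly $|\hat f|\le c$. The family $f\circ\gamma$, $\gamma\in\Gamma$,
is equicontinuous. So $\sup_\gamma|f\circ\gamma|$ is a continuous, bounded, invariant
plurisubharmonic function, and by (L) it is identically $c$. Fix $y\in Y$ and choose
$\gamma_n$ with $|f(\gamma_ny)|\to c$. By Montel's theorem and the maximum principle we
may assume that $f\circ\gamma_n$ converges to a constant $a$ with $|a|=c$.

Write $\gamma_n=k_na_nk_n'$, with $k_n,k_n'\in K$ and $\log a_n$ in the closed positive
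chamber. The operators $\Ad(a_n)$ are bounded on the Lie algebra of
$\bar N_\emptyset$. After passing to a subsequence, these operators and the
$k_n,k_n'$ converge. Then $\gamma_n$ converges locally uniformly on a translate $U$ of
$U_\emptyset$ to a continuous map $\psi:U\to F$.

Choose $\xi\in U$ and a sequence $\delta_j\to\xi$ in $\Gamma$. For each $j$ choose
$n_j\ge j$ with $|f(\gamma_{n_j}\delta_jy)-a|<1/j$. By the uniform convergence near
$\xi$ we have $\gamma_{n_j}\delta_j\to\psi(\xi)$. Hence $\hat f(\psi(\xi))=a$.
\end{proof}

By a {\it Hermitian factor} of $G/K$ we mean a domain $\Omega$ for which
$(\Pi,\Omega)$ is admissible. It is a product, possibly empty, of irreducible factors
of $G/K$, each with an invariant complex structure.

\begin{thm}\label{period}
Assume {\rm (L)}. There are a Hermitian factor $\Omega$ of $G/K$ and a
$\Gamma$-equivariant holomorphic map $\Phi:Y\to\Omega$ such that
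$$\Phi^*:A(\Omega)\longrightarrow\cB(Y)$$
is an isometric isomorphism. Every equivariant holomorphic map from $Y$ to a Hermitian
factor of $G/K$ is $\Phi$ followed by a projection. In particular, if $G$ has no
Hermitian simple factor, then $\cB(Y)=\C$.
\end{thm}

\begin{proof}
By Lemma \ref{max}, $f\mapsto\hat f$ identifies $\cB(Y)$ with a closed
$\Gamma$-invariant subalgebra of $C(F)$. If $\hat f$ is real, the same lemma gives
$|e^{\pm if}|\le1$. Then $f$ is real and hence constant. In Theorem \ref{main} we must
therefore have $S=\Pi$, and the subalgebra is $A(\Omega)$ for a Hermitian factor
$\Omega$.

Let $\iota:A(\Omega)\to\cB(Y)$ be the inverse isomorphism. For $y\in Y$ the character
$\varphi\mapsto(\iota\varphi)(y)$ is evaluation at a point
$\Phi(y)\in\overline\Omega$. Thus $\iota=\Phi^*$. The map $\Phi$ is equivariant, and it
is holomorphic because its coordinates lie in $\cB(Y)$. Suppose that $\Phi(y)$ lies in
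the boundary of $\Omega$. By convexity, some non-zero linear function $\varphi$ attains
its maximum modulus on $\overline\Omega$ at $\Phi(y)$. Then $\varphi\circ\Phi$ is
constant, contrary to the injectivity of $\iota$. So $\Phi(Y)\subset\Omega$.

Now let $\Psi:Y\to\Omega'$ be an equivariant holomorphic map to a Hermitian factor, and
let $\varphi\in A(\Omega')$. By Lemma \ref{hardy}, $\varphi(\gamma_nz)$ is the integral
of the boundary function of $\varphi$ against $\gamma_n\nu_z$, where $\nu_z$ is a
probability measure with bounded density with respect to $\nu$. Hence
$\varphi\circ\Psi\in\cB(Y)$, with the same boundary function as $\varphi$. This gives
$A(\Omega')\subset A(\Omega)$. Taking Poisson transforms, we see that $\Omega'$ is a
factor of $\Omega$ with the same complex structure. If ${\rm pr}$ is the projection,
then $\varphi\circ\Psi$ and $\varphi\circ{\rm pr}\circ\Phi$ have the same boundary
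function. By Lemma \ref{max} they are equal, and so $\Psi={\rm pr}\circ\Phi$.
\end{proof}

We close by returning to the cycle domain, which shows that (L) cannot be omitted.
Let $G=PSL_n(\R)$, $n\ge3$. Up to scalars, the points of $\Omega_{\rm AG}$ are complex
symmetric matrices $Z$ with positive definite imaginary part, and the action is
$Z\mapsto gZg^t$. For non-zero $v,w\in\R^n$ the ratio $v^tZv/w^tZw$ avoids the
half-line $(-\infty,0]$, so its principal square root has positive real part. For a
compactly supported continuous function $\chi\ge0$ put
$$f(Z)=\iint\frac{\chi(v,w)}{1+\sqrt{v^tZv/w^tZw}}\;dv\,dw .$$
This is a bounded holomorphic function on $\Omega_{\rm AG}$. If $\gamma_k\to\xi$, every
limit of $\gamma_k/\|\gamma_k\|$ has rank one, and its image is the line $\R e$ of the
flag $\xi$. By dominated convergence $f$ has the continuous boundary values
$$\hat f(\xi)=\iint\chi(v,w)\,\frac{|e^tw|}{|e^tv|+|e^tw|}\;dv\,dw .$$
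These are real, and they are non-constant if $\chi$ is concentrated near an
orthonormal pair. So for this non-Hermitian group the cycle domain carries
non-constant functions with continuous boundary values. By Theorem \ref{period}, no
$\Gamma$-covering of a compact or quasi-projective manifold does.

\end{document}
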